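\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amscd,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}_g}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

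\begin{document}
\title{Stein coverings of the moduli space of curves defined by nilpotent fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quotient of Teichm\"uller space by the Johnson kernel is a Stein manifold, although the Dehn twists around the boundary of compact type act trivially on it. As an application, we decide holomorphic convexity for every Galois covering of the moduli space of curves of genus $g \geq 3$ on which the Torelli group acts through a nilpotent group. The covering is Stein if this group is infinite, and it is not holomorphically convex otherwise. In particular, the Johnson kernel is maximal among the normal subgroups with Stein quotient.
\end{abstract}

\tableofcontents

\section*{Introduction}

The problem of deciding which infinite coverings of an algebraic variety are holomorphically convex goes back to Shafarevich. The moduli space $\cM_g$ of curves of genus $g \geq 3$ has a natural tower of infinite coverings, defined by the monodromy on the nilpotent quotients of the fundamental group $\pi$ of a curve. Let $\cX_g$ be Teichm\"uller space, $\Gamma_g$ the mapping class group, and $J_g(k)$ the kernel of the outer action of $\Gamma_g$ on the maximal $k$-step nilpotent quotient of $\pi$. Then $J_g(1)$ is the Torelli group $I_g$, and $J_g(2)$ is the Johnson kernel $K_g$. We ask which of the manifolds $\cX_g/J_g(k)$ are Stein.

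The following results bear on this question.
\begin{enumerate}
\item[(1)] Teichm\"uller space is Stein, by Bers--Ehrenpreis \cite{be}.
\item[(2)] The Torelli space $\cX_g/I_g$ is not Stein. Its period map has finite fibers, but the image misses a subset of codimension two of its closure (see \cite{hl}, \cite{h06} for this geometry).
\item[(3)] Holomorphic convexity is known for large classes of coverings with nilpotent or linear Galois group. See Katzarkov \cite{ka} and Eyssidieux--Katzarkov--Pantev--Ramachandran \cite{ekpr} for projective varieties, and Aguilar--Campana \cite{ac} and Bakker--Brunebarbe--Tsimerman \cite{bbt} for quasi-projective varieties. In the latter case one assumes that the local monodromy at infinity is infinite, or else one first adds the part of the boundary where it is finite.
\end{enumerate}
By Oda's criterion for good reduction (\cite{oda}, \cite{amo}), every degeneration to a singular stable curve has infinite monodromy on the $3$-step nilpotent quotient of $\pi$. So the coverings with $k \geq 3$ are of the kind to which the methods in (3) are adapted.

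The covering with $k=2$ is not of this kind, because $K_g$ is generated by the Dehn twists along separating curves. It extends without ramification over the curves of compact type, as Torelli space does, and the methods in (3) speak about this extension. They do not distinguish $k=1$ from $k=2$: both extensions are holomorphically convex, and both contain rational curves when $g \geq 4$. As far as we know, the case $k=2$ has not been decided before.

The purpose of this article is to prove that \emph{$\cX_g/K_g$ is a Stein manifold}. In fact the quotient remains Stein when $K_g$ is enlarged by a sublattice of half rank in $I_g/K_g$, attached to a Lagrangian subspace of the homology of the curve (Theorem \ref{thm:main}). From this we deduce the answer for every Galois covering of $\cM_g$ on which $I_g$ acts through a nilpotent group (Theorem \ref{thm:class}).

The proof rests on the work of Hain and Reed \cite{hr}, who attached a line bundle to the Ceresa cycle and expressed it through the Hodge bundle and the boundary divisors. We also use the familiar device of lifting a proper period map to a Stein covering of its target, as in \cite{ka}. Our observation is that their line bundle becomes trivial on this Stein covering. Their formula then produces one holomorphic function whose zero set is the whole boundary of compact type. The inverse of this function takes over the role which infinite local monodromy plays in (3).

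The sections are arranged as follows. In Section 1 we collect the facts on Stein manifolds, the Torelli group and curves of compact type which we need. In Section 2 we recall the construction of Hain and Reed and put their result in the form in which it will be used. In Section 3 we define some Stein coverings of the universal intermediate Jacobian and trivialize their line bundle on them. In Section 4 we state and prove the main results, and we end with applications to pointed curves and to the Casson invariant.

\section*{Conventions}

The genus $g$ is at least $3$. Spaces, maps and line bundles are complex analytic. A covering is unramified, in the orbifold sense when the base is $\cM_g$. Coverings defined as fiber products are allowed to be disconnected. A map is finite if it is proper and has finite fibers. For a subgroup $N \subseteq \Gamma_g$, we regard $\cX_g/N$ as a normal complex space. It is a manifold when $N \subseteq I_g$, because $I_g$ acts freely on $\cX_g$. For an abelian group $A$ and a field $F$, we put $A_F := A \otimes_{\Z} F$.

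\section{Preliminaries}

We begin with the classical properties of Stein manifolds which we use.

\begin{prop}\label{prop:stein}
$(1)$ A complex space which admits a finite map to a Stein space is Stein. \\
$(2)$ A connected covering of a Stein manifold is Stein. \\
$(3)$ The complement of a hypersurface in a Stein manifold is Stein. \\
$(4)$ Let $X$ be a Stein manifold. A line bundle on $X$ whose first Chern class vanishes in $H^2(X,\Z)$ is trivial, and the winding number map $H^0(X,\cO_X^{\times}) \lra H^1(X,\Z)$ is surjective. \\
$(5)$ If $X$ is holomorphically convex and $(x_n)_n$ is a sequence in $X$ without convergent subsequence, then some holomorphic function on $X$ is unbounded on $(x_n)_n$.
\end{prop}

For (1), (4) and (5), see \cite{gr79}. The assertion (2) is proved in \cite{st}, and (3) follows from \cite{dg}.

Next we recall Johnson's results. Let $H$ be the first integral homology group of a closed oriented surface of genus $g$, let $\omega \in \bigwedge^2 H$ be the element dual to the intersection form, and put
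$$ V := \textstyle{\bigwedge^3} H/(\omega \wedge H), \qquad r := \frac12\binom{2g}{3} - g. $$
The map $x \mapsto \omega \wedge x$ is injective modulo every prime, so $V$ is a free abelian group of rank $2r$. The representation $V_{\Q}$ of the algebraic group $\Sp_{2g}$ is irreducible and nontrivial, and $-1$ acts on it by $-1$. Hence it is faithful. Since $\Sp_{2g}(\Z)$ is Zariski dense in $\Sp_{2g}$, the space $V_{\Q}$ is also a faithful irreducible representation of $\Sp_{2g}(\Z) = \Gamma_g/I_g$.

\begin{thm}[Johnson \cite{j80}, \cite{j83}, \cite{j85}]\label{thm:johnson}
The group $I_g$ is finitely generated. There is a $\Gamma_g$-equivariant surjection $\tau: I_g \lra V$ with kernel $K_g$, and it induces an isomorphism $H_1(I_g,\Q) \cong V_{\Q}$. The group $K_g$ is generated by the Dehn twists along separating simple closed curves.
\end{thm}

Finally we introduce our geometric setting. A marking of a stable curve $C$ of compact type is a symplectic isomorphism $H \cong H_1(C,\Z)$. We denote by $\ol{T}$ the moduli space of marked stable curves of compact type of genus $g$, by $\h$ the Siegel space, and by
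$$ p: \ol{T} \lra \h $$
the period map. The locus $T \subseteq \ol{T}$ of smooth curves is the Torelli space $\cX_g/I_g$. We put $\Delta := \ol{T} \setminus T$.

The space $\ol{T}$ is a connected manifold of dimension $3g-3$, locally isomorphic to the universal deformation space of the curve. In particular $\Delta$ is a normal crossing divisor, locally defined by the product of the smoothing parameters of the nodes. We have $\Delta = \bigcup_{1 \leq h \leq g/2} \Delta_h$, where $\Delta_h$ is the locus of curves with a node separating them into parts of genus $h$ and $g-h$. The map $p$ is proper, because it is a base change of the Torelli morphism on curves of compact type. For these standard facts, see \cite{dm} and \cite{h06}.

The Jacobian of a curve of compact type is the product of the Jacobians of its components. As a principally polarized abelian variety, it is indecomposable if and only if the curve is smooth. Hence
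\begin{equation}\label{eq:saturated}
p^{-1}(p(\Delta)) = \Delta.
\end{equation}
By the Torelli theorem, each fiber of $p|_T$ has at most two points.

\begin{prop}\label{prop:W}
Let $\ol{T} \lra W \lra \h$ be the Stein factorization of $p$. Then $W$ is a normal connected complex space, and $T \lra W$ is an open immersion whose complement is a nonempty analytic subset of codimension at least $2$. Moreover, if a sequence in $T$ converges to a point of $W \setminus T$, its image in $\cM_g$ has no convergent subsequence.
\end{prop}

\begin{proof}
The space $W$ is normal and connected because $\ol{T}$ is so. By \eqref{eq:saturated} and the Torelli theorem, $p$ is finite over $\h \setminus p(\Delta)$. Thus $T$ is identified with the inverse image of this open set in $W$. Its complement is analytic, nonempty and finite over $p(\Delta)$. The dimension of $p(\Delta_h)$ is $1 + (3g-6)$ for $h=1$, and it is $(3h-3) + (3(g-h)-3)$ for $h \geq 2$. Both numbers are at most $3g-5$, which gives the bound on the codimension.

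Along a sequence as in the last assertion, the Jacobians converge to a decomposable principally polarized abelian variety. A subsequence converging in $\cM_g$ would have an indecomposable limit. This is impossible because $\h/\Sp_{2g}(\Z)$ is Hausdorff.
\end{proof}

\section{Construction of Hain and Reed}

In this section we recall the normal function of the Ceresa cycle and the line bundle attached to it. The results here are due to Hain and to Hain--Reed.

A point $z \in \h$ defines a Hodge structure of weight $-1$ on $H$. We denote by $F_z \subseteq H_{\C}$ its subspace of type $(0,-1)$. This is a Lagrangian subspace on which the Hermitian form $\sqrt{-1}\,\langle x,\ol{x} \rangle$ is definite, where $\langle\,,\rangle$ is the intersection form. After a Tate twist, $V$ also carries a Hodge structure of weight $-1$, with
$$ F_z^0V = \text{the image of } \textstyle{\bigwedge^2} F_z \wedge H_{\C} \text{ in } V_{\C}. $$
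Let $Z \lra \h$ be the holomorphic vector bundle with fibers $V_{\C}/F^0_zV$. The lattice $V$ acts on it by translation, and the quotient
$$ \cJ := Z/V \lra \h $$
is the family of intermediate Jacobians of $V$. The space $Z$ is contractible and it is the universal covering of $\cJ$. Thus $\pi_1(\cJ) = V$, and $H^2(\cJ,\Z)$ is the group of alternating forms on $V$. The group $\Sp_{2g}(\Z)$ acts on $\cJ$.

Pulling back the Poincar\'e bundle by a polarization of $V$, one obtains the biextension line bundle $\cB$ on $\cJ$. We normalize it as in \cite{hr}. It is an $\Sp_{2g}(\Z)$-equivariant holomorphic line bundle with a smooth Hermitian metric. Let $\cL$ be the pullback to $\cJ$ of the determinant of the Hodge bundle on $\h$, with its Hodge metric. We put
$$ \cN := \cB \otimes \cL^{\otimes -(8g+4)}. $$

For a marked smooth curve $C$, the cycle $C - C^-$ in $\Jac(C)$ has an Abel--Jacobi image in the fiber of $\cJ$. It does not depend on the base point used to embed $C$. This defines a holomorphic map $\nu: T \lra \cJ$ over $\h$.

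\begin{thm}[Hain \cite{h95}, Hain--Reed \cite{hr}]\label{thm:hr}
$(1)$ The map $\nu$ extends to a holomorphic map $\nu: \ol{T} \lra \cJ$ over $\h$. \\
$(2)$ The homomorphism $\nu_*: I_g = \pi_1(T) \lra \pi_1(\cJ) = V$ is $2\tau$, up to sign. \\
$(3)$ The line bundle $\nu^*\cN$ has a nowhere vanishing holomorphic section $\sigma$ over $T$ with the following property. Let $t \mapsto C_t$ be a holomorphic disc in $\ol{T}$ which meets $\Delta$ only at $t=0$, transversally, at a curve with one node and with components of genus $h$ and $g-h$. Then
$$ \log \| \sigma(C_t) \| = -4h(g-h)\log|t| + O(1) \quad (t \to 0). $$
\end{thm}

In (3), the section $\sigma$ comes from the isomorphism between the biextension bundle and the $(8g+4)$-th power of the Hodge line bundle on $\cM_g$. The function $\log\|\sigma\|$ is the invariant $\beta_g$ of \cite{hr}, and the displayed formula is the reducible case of the first theorem there. We need it along the whole boundary, including the curves with several nodes.

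\begin{cor}\label{cor:div}
The section $\sigma$ extends to a meromorphic section of $\nu^*\cN$ on $\ol{T}$, with divisor
$$ -\sum_{1 \leq h \leq g/2} 4h(g-h)\Delta_h. $$
\end{cor}

\begin{proof}
This is also contained in \cite{hr}, but we include the deduction. Take a coordinate polydisc in $\ol{T}$ on which $\Delta = \{t_1 \cdots t_m = 0\}$, with $\{t_i = 0\} \subseteq \Delta_{h_i}$. Let $e$ be a frame of $\nu^*\cN$ on it, and put
$$ u := (\sigma/e) \prod_{i=1}^m t_i^{4h_i(g-h_i)}. $$
This function is holomorphic and nowhere zero outside $\Delta$. By Theorem \ref{thm:hr}(1), $\log\|e\|$ is continuous on the polydisc. Fix $i \leq m$, and fix all the coordinates other than $t_i$, with $t_j \neq 0$ for $j \leq m$, $j \neq i$. By Theorem \ref{thm:hr}(3), both $u$ and $u^{-1}$ stay bounded as $t_i \to 0$. So their Laurent expansions contain no negative power of $t_i$. This holds for every $i \leq m$, hence $u$ extends to a unit on the polydisc.
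\end{proof}

\section{Lagrangian coverings of the intermediate Jacobian}

In this section we define some coverings of $\cJ$ which are Stein and on which $\cN$ is trivial. We fix a Lagrangian subspace $\ell \subseteq H_{\Q}$.

\begin{defn}\label{def:L}
Let $L_{\ell} \subseteq V$ be the intersection of $V$ with the image of $\bigwedge^2 \ell \wedge H_{\Q}$ in $V_{\Q}$. We put $N_{\ell} := \tau^{-1}(L_{\ell})$, so that $K_g \subseteq N_{\ell} \subseteq I_g$.
\end{defn}

\begin{lem}\label{lem:L}
$(1)$ For every $z \in \h$, we have $V_{\C} = (L_{\ell})_{\C} \oplus F^0_zV$. In particular, $L_{\ell}$ has rank $r$. \\
$(2)$ Every $\Sp_{2g}(\Z)$-invariant bilinear form on $V$ vanishes on $L_{\ell} \times L_{\ell}$.
\end{lem}

\begin{proof}
(1) The form $\sqrt{-1}\,\langle x,\ol{x} \rangle$ vanishes on $\ell_{\C}$ and is definite on $F_z$. Hence $H_{\C} = \ell_{\C} \oplus F_z$. Grade $\bigwedge^3 H_{\C}$ by the number of factors in $F_z$. Then $\bigwedge^2\ell_{\C} \wedge H_{\C}$ is the sum of the parts of degree $0$ and $1$, and $\bigwedge^2 F_z \wedge H_{\C}$ is the sum of the parts of degree $2$ and $3$.

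Since $\ell_{\C}$ and $F_z$ are both Lagrangian, $\omega$ belongs to $\ell_{\C} \wedge F_z$. So $\omega \wedge H_{\C}$ is a graded subspace, and the decomposition passes to $V_{\C}$. The statement on the rank follows because $\dim F^0_zV = r$.

(2) By Zariski density, such a form is invariant under $\Sp_{2g}(\Q)$. Choose a Lagrangian complement $\ell'$ of $\ell$ in $H_{\Q}$, and consider the symplectic transformation which is multiplication by $2$ on $\ell$ and by $1/2$ on $\ell'$. It acts diagonalizably on $(L_{\ell})_{\Q}$, with eigenvalues in $\{2,8\}$. No product of two of these numbers is $1$, so the form vanishes on this subspace.
\end{proof}

\begin{prop}\label{prop:ZL}
Let $L$ be either $0$ or $L_{\ell}$, and put $Z_L := Z/L$. Then $Z_L$ is a Stein manifold, and the pullback of $\cN$ by the covering $Z_L \lra \cJ$ is trivial.
\end{prop}

\begin{proof}
By Lemma \ref{lem:L}(1), the natural map $\h \times (L_{\ell})_{\C} \lra Z$ is an isomorphism of holomorphic vector bundles, compatible with translation by $L_{\ell}$. Hence
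$$ Z_0 \cong \h \times \C^r, \qquad Z_{L_{\ell}} \cong \h \times (\C^{\times})^r. $$
These manifolds are Stein, since $\h$ is a convex domain.

The group $H^2(Z_L,\Z)$ is the group of alternating forms on $L$, and the pullback $H^2(\cJ,\Z) \lra H^2(Z_L,\Z)$ is the restriction of forms. As $\cN$ is equivariant, $c_1(\cN)$ is an $\Sp_{2g}(\Z)$-invariant form on $V$. Its restriction to $L$ is zero by Lemma \ref{lem:L}(2). We conclude by Proposition \ref{prop:stein}(4).
\end{proof}

\section{Holomorphic convexity of coverings of the moduli space}

We now combine the previous two sections to construct Stein coverings of $\cM_g$, and we use Proposition \ref{prop:W} to treat the remaining ones.

\subsection{Statement of main results and first reductions}

Our first main result is the following.

\begin{thm}\label{thm:main}
There exist finite holomorphic maps
$$ \cX_g/K_g \lra \h \times \C^{r+1}, \qquad \cX_g/N_{\ell} \lra \h \times (\C^{\times})^r \times \C, $$
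the latter for every Lagrangian subspace $\ell \subseteq H_{\Q}$. Consequently $\cX_g/N$ is a Stein manifold for every subgroup $N$ of $N_{\ell}$. In particular, this holds for $N = K_g$ and for $N = J_g(k)$ with $k \geq 2$.
\end{thm}

The second one concerns Galois coverings.

\begin{thm}\label{thm:class}
Let $N$ be a normal subgroup of $\Gamma_g$ such that the image $G$ of $I_g$ in $\Gamma_g/N$ is nilpotent. Then the following conditions are equivalent.
\begin{enumerate}
\item[{\rm (a)}] $\cX_g/N$ is Stein.
\item[{\rm (b)}] $\cX_g/N$ is holomorphically convex.
\item[{\rm (c)}] $G$ is infinite.
\item[{\rm (d)}] $N \subseteq K_g$.
\end{enumerate}
In particular, $\cX_g/J_g(k)$ is Stein if and only if $k \geq 2$, and no normal subgroup of $\Gamma_g$ strictly containing $K_g$ has a holomorphically convex quotient.
\end{thm}

The hypothesis of Theorem \ref{thm:class} holds for the kernel of any finite-dimensional representation of $\Gamma_g$ on which $I_g$ acts unipotently. We first dispose of the group-theoretic part of the statement.

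\begin{prop}\label{prop:group}
Let $N$ be a normal subgroup of $\Gamma_g$ such that $I_g/(I_g \cap N)$ has infinite abelianization. Then $N \subseteq K_g$.
\end{prop}

\begin{proof}
The abelianization is finitely generated by Theorem \ref{thm:johnson}, so it has positive rank. Hence $\tau(I_g \cap N)$ spans a proper subspace of $V_{\Q} = H_1(I_g,\Q)$. This subspace is stable under $\Sp_{2g}(\Z)$, so it is zero. As $V$ is torsion free, we get $I_g \cap N \subseteq K_g$.

Now $[N,I_g] \subseteq I_g \cap N \subseteq K_g$, so $N$ acts trivially on $V = I_g/K_g$. Since $\Sp_{2g}(\Z)$ acts faithfully on $V$, we have $N \subseteq I_g$. Therefore $N = I_g \cap N \subseteq K_g$.
\end{proof}

\subsection{A defining function for the boundary}

In this subsection, $L$ is either $0$ or $L_{\ell}$. We define $\ol{Y}$ by the Cartesian diagram
\begin{equation}\label{eq:cart}
\begin{CD}
\ol{Y} @>{\wt{\nu}}>> Z_L \\
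@V{q}VV @VVV \\
\ol{T} @>{\nu}>> \cJ,
\end{CD}
\end{equation}
and we put $Y := q^{-1}(T)$. The map $q$ is a Galois covering with group $V/L$.

\begin{lem}\label{lem:Y}
$(1)$ Each connected component of $Y$ is isomorphic to $\cX_g/\tau^{-1}(L)$. \\
$(2)$ The map $\wt{\nu}$ is proper, and each fiber of $\wt{\nu}|_Y$ has at most two points.
\end{lem}

\begin{proof}
(1) By Theorem \ref{thm:hr}(2), the covering $Y \lra T$ is classified by the homomorphism $\pm 2\tau: I_g \lra V/L$. Since $V/L$ is torsion free, its kernel is $\tau^{-1}(L)$.

(2) Let $A \subseteq \cJ$ be compact and let $A'$ be its image in $\h$. Then $\nu^{-1}(A)$ is a closed subset of the compact set $p^{-1}(A')$. Hence $\nu$ is proper, and so is its base change $\wt{\nu}$. Since \eqref{eq:cart} is Cartesian, $q$ maps each fiber of $\wt{\nu}|_Y$ injectively into a fiber of $p|_T$. The latter has at most two points.
\end{proof}

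\begin{prop}\label{prop:f}
There exists a holomorphic function $f$ on $\ol{Y}$ with divisor
$$ \sum_{1 \leq h \leq g/2} 4h(g-h)\, q^*\Delta_h. $$
In particular, $Y = \{y \in \ol{Y} \mid f(y) \neq 0\}$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:ZL}, the pullback of $\cN$ to $Z_L$ has a nowhere vanishing holomorphic section $\epsilon$. By \eqref{eq:cart}, $\wt{\nu}^*\epsilon$ is a nowhere vanishing section of $q^*\nu^*\cN$ on the whole of $\ol{Y}$. Put
$$ f := \wt{\nu}^*\epsilon \, / \, q^*\sigma. $$
By Corollary \ref{cor:div}, this is a meromorphic function with the stated divisor. All the coefficients $4h(g-h)$ are positive. So $f$ is holomorphic, and its zero set is exactly $q^{-1}(\Delta)$.
\end{proof}

\begin{rem}\label{rem:notstein}
Lemma \ref{lem:Y} shows that $\ol{Y}$ is holomorphically convex. It is not Stein when $g \geq 4$. Indeed, attach four fixed pointed curves of positive genus to a varying stable curve of genus zero with four marked points. This gives a nonconstant map $\mathbb{P}^1 \lra \ol{T}$, which lifts to $\ol{Y}$. So Proposition \ref{prop:stein}(3) cannot be applied to $Y \subseteq \ol{Y}$.

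Holomorphic convexity of $\ol{Y}$ alone is not enough either, as the example $T \subseteq \ol{T}$ shows. The difference between the two cases is Proposition \ref{prop:f}.
\end{rem}

\begin{rem}
The winding number of $f$ along a loop representing a Dehn twist of genus $h$ is $\pm 4h(g-h)$. Thus these twists, which are trivial in the Galois group of the covering, act nontrivially on $\log f$. On $K_g$, the winding number of $f$ is proportional to Morita's invariant homomorphism, the core of the Casson invariant (see \cite{mo}, and \cite{hr} for its relation to $\cB$).
\end{rem}

\subsection{Coverings which are not holomorphically convex}

Let $W$ be as in Proposition \ref{prop:W}. Take a point $w \in W \setminus T$ and a connected open neighborhood $\Omega$ of $w$. Since $W$ is normal, $\Omega^{\circ} := \Omega \cap T$ is connected. We choose a point of $\cX_g$ above $\Omega^{\circ}$ as base point, and we denote by $P \subseteq I_g$ the image of $\pi_1(\Omega^{\circ})$.

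\begin{prop}\label{prop:hartogs}
Let $N$ be a subgroup of $\Gamma_g$ such that $N \cap P$ has finite index in $P$. Then $\cX_g/N$ is not holomorphically convex. In particular, this holds if $N \cap I_g$ has finite index in $I_g$.
\end{prop}

\begin{proof}
Let $\Omega' \lra \Omega^{\circ}$ be the finite covering corresponding to the inverse image of $N \cap P$ in $\pi_1(\Omega^{\circ})$. The map $\Omega' \lra T$ lifts to $\cX_g/(N \cap I_g)$. This gives a holomorphic map $\iota: \Omega' \lra \cX_g/N$ over $\cM_g$. Take a sequence $(x_n)_n$ in $\Omega'$ whose image in $\Omega$ converges to $w$. By the last assertion of Proposition \ref{prop:W}, $(\iota(x_n))_n$ has no convergent subsequence.

Let $\varphi$ be a holomorphic function on $\cX_g/N$. Consider the elementary symmetric functions of the values of $\varphi \circ \iota$ on the fibers of $\Omega' \lra \Omega^{\circ}$. They are holomorphic on $\Omega^{\circ}$. Since $\Omega$ is normal and $\Omega \setminus \Omega^{\circ}$ has codimension at least $2$, they extend to $\Omega$ by the second Riemann extension theorem \cite{gr84}. So the numbers $\varphi(\iota(x_n))$ are roots of monic polynomials of fixed degree with bounded coefficients, and hence they are bounded. By Proposition \ref{prop:stein}(5), $\cX_g/N$ is not holomorphically convex.
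\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be $0$ or $L_{\ell}$, and let $f$ be as in Proposition \ref{prop:f}. We claim that the holomorphic map
$$ \Phi := (\wt{\nu}, 1/f): Y \lra Z_L \times \C $$
is finite. Its fibers are finite by Lemma \ref{lem:Y}(2). For a compact set $A \subseteq Z_L$ and a real number $R > 0$, we have
$$ \Phi^{-1}(A \times \{c \in \C \mid |c| \leq R\}) = \{ y \in \wt{\nu}^{-1}(A) \mid |f(y)| \geq 1/R \}. $$
Here $\wt{\nu}^{-1}(A)$ is taken in $\ol{Y}$, and the equality holds because $f$ vanishes on $\ol{Y} \setminus Y$. The right hand side is closed in $\wt{\nu}^{-1}(A)$, which is compact by Lemma \ref{lem:Y}(2). So $\Phi$ is proper, and the claim follows.

Now restrict $\Phi$ to a connected component of $Y$. By Lemma \ref{lem:Y}(1) and the description of $Z_L$ in the proof of Proposition \ref{prop:ZL}, we obtain the two finite maps in the statement. Thus $\cX_g/K_g$ and $\cX_g/N_{\ell}$ are Stein by Proposition \ref{prop:stein}(1). For $N \subseteq N_{\ell}$, the manifold $\cX_g/N$ is a covering of $\cX_g/N_{\ell}$, so it is Stein by Proposition \ref{prop:stein}(2).
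\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
It is clear that (a) implies (b), and (b) implies (c) by Proposition \ref{prop:hartogs}. A finitely generated nilpotent group with finite abelianization is finite. So (c) implies (d) by Proposition \ref{prop:group}. Finally, (d) implies (a) by Theorem \ref{thm:main}.

If a normal subgroup $N$ contains $K_g$, then $G$ is a quotient of $V$, so the equivalence applies to it. Thus $\cX_g/N$ is holomorphically convex only if $N = K_g$. Together with Theorem \ref{thm:main}, this gives the last assertions.
\end{proof}

\subsection{Applications to pointed curves and to the Casson invariant}

Let $\cX_{g,n}$ and $\Gamma_{g,n}$ be the Teichm\"uller space and the pure mapping class group of a surface of genus $g$ with $n$ marked points. Let $I_{g,n} \subseteq \Gamma_{g,n}$ be the inverse image of $I_g$, and let $K_{g,n}$ be the kernel of $I_{g,n} \lra H_1(I_{g,n},\Q)$. By Theorem \ref{thm:johnson}, $K_{g,0} = K_g$.

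\begin{thm}\label{thm:pointed}
The manifold $\cX_{g,n}/K_{g,n}$ is Stein for every $n \geq 0$.
\end{thm}

\begin{proof}
Let $\cC \lra T$ be the universal curve. Its relative Jacobian is $(T \times \C^g)/H$, where $H$ acts through the normalized periods. The map $x \mapsto \cO_C((2g-2)x) \otimes \Omega_C^{-1}$ from $\cC$ to this Jacobian is proper and nonconstant on each fiber $C$, so it is finite. Let $\wt{\cC}$ be the pullback of $T \times \C^g$ by this map. It is a Galois covering of $\cC$ with group $H$, and it is finite over $T \times \C^g$.

Let $\cC^n$ and $\wt{\cC}^n$ be the $n$-fold fiber products over $T$. The complement of the diagonals in $\cC^n$ is $\cX_{g,n}/I_{g,n}$. Over this complement, the covering $\wt{\cC}^n \lra \cC^n$ is classified by a homomorphism $\alpha: I_{g,n} \lra H^n$.

The manifold $\wt{\cC}^n \times_T (\cX_g/K_g)$ is finite over $(\cX_g/K_g) \times \C^{gn}$. So it is Stein by Theorem \ref{thm:main}. Let $X$ be the complement in it of the inverse image of the diagonals. It is Stein by Proposition \ref{prop:stein}(3). By construction, $X$ is the covering of $\cX_{g,n}/I_{g,n}$ classified by
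$$ (\alpha, \tau): I_{g,n} \lra H^n \times V. $$
The target is a torsion free abelian group, so the kernel contains $K_{g,n}$. Hence $\cX_{g,n}/K_{g,n}$ is a covering of a connected component of $X$, and it is Stein by Proposition \ref{prop:stein}(2).
\end{proof}

For the last application, fix a Heegaard splitting of genus $g$ of the sphere $S^3$. Regluing it by $\phi \in K_g$ gives a homology sphere $S^3_{\phi}$. Morita \cite{mo} proved that the Casson invariant $\phi \mapsto \lambda(S^3_{\phi})$ is a homomorphism $K_g \lra \Z$.

\begin{cor}\label{cor:casson}
There exists a holomorphic function $u$ on Teichm\"uller space such that
$$ u(\phi x) - u(x) = \lambda(S^3_{\phi}) \quad (\phi \in K_g, \ x \in \cX_g). $$
The same is true with any homomorphism $K_g \lra \Z$ on the right hand side.
\end{cor}

\begin{proof}
A homomorphism $K_g \lra \Z$ is an element of $H^1(\cX_g/K_g,\Z)$. By Theorem \ref{thm:main} and Proposition \ref{prop:stein}(4), it is the winding number of a nowhere vanishing holomorphic function $v$ on $\cX_g/K_g$. It suffices to take for $u$ a branch of $(2\pi\sqrt{-1})^{-1}\log v$ on the simply connected space $\cX_g$.
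\end{proof}

\end{document}
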